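\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{main}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb C}
\renewcommand{\P}{\mathbb P}
\newcommand{\T}{\mathcal T}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\D}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\dv}{div}

\title{On the algebraization of webs of large rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study $d$-webs of codimension $r$, with $d$ large, whose rank is a fixed fraction of the Chern--Griffiths bound. However small the fraction, a positive proportion of the foliations is defined by incidence with a family of compact curves in a space of dimension $r+1$, or is pulled back from a planar web. For webs of type $(r,n)$ with $r\ge2$, any fraction greater than $(n-1)/(n-1+\lceil r/2\rceil)$ forces more than half of the foliations to be algebraic.
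\end{abstract}

\maketitle

The subject of this article is the converse of Abel's theorem for webs that are not of maximal rank. We first state the outcome. The terms are defined in Chapter~1.

\smallskip
The rank of a $d$-web of type $(r,n)$ is at most the number
\[
\rho_{r,n}(d)=\sum_{h\ge0}\binom{r-1+h}{r-1}\max\bigl(d-(r+h)(n-1)-1,0\bigr)
\]
of Chern and Griffiths \cite{CG2}. Webs attaining this bound were algebraized by Bol \cite{BB} and Tr\'epreau \cite{Tr} for $r=1$, $n\ge3$, and by Pirio and Tr\'epreau \cite{PT} for $r\ge2$. Their proofs start from an equality. The numbers of abelian relations of valuation $0$ and $1$ must be as large as possible, and this produces rational normal curves.

These theorems correspond to the description of the curves of maximal genus by Castelnuovo. For curves one knows much more: since Halphen, a genus of the order of $d^2$ is known to force a curve of degree $d$ onto a surface of bounded degree. One may ask whether a web, for which no algebraic model is given in advance, must come from algebraic geometry as soon as it has many abelian relations. We prove the following.

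\begin{main}
Fix $r\ge1$, $n\ge2$, $m\ge rn$ and $\lambda>0$. Let $\T$ be a $d$-web of type $(r,n)$ in dimension $m$, of rank at least $\lambda\rho_{r,n}(d)$, with $d$ large.
\begin{enumerate}
\item At a general point, $\T$ contains an incidence subweb, or (if $r=1$) a planar subweb, with at least $cd$ foliations, where $c=c(m,r,\lambda)>0$.
\item Suppose that $r\ge2$ and
\[
\lambda>\frac{n-1}{n-1+\lceil r/2\rceil}.
\]
Then more than half of the foliations form an algebraic incidence web, attached to a projective variety $X$ of dimension $r+1$. The abelian relations given by residues of rational forms on $X$ span a space of dimension at least $\frac34\rk\T$.
\end{enumerate}
\end{main}

For $n=2$ the foliations are only assumed to be pairwise transverse, and the fraction in (2) is at most $1/2$. For every $n$ it tends to $0$ as the codimension grows.

We also prove algebraicity for arbitrarily small $\lambda$, and even for ranks $Cd^r$, when the conormal spaces sweep out a scroll with mild singularities. We have not been able to remove this condition, so we do not know whether the incidence webs in (1) can always be taken algebraic. Our results are asymptotic in $d$, and they say nothing about the planar case.

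\section{Introduction}

We fix the terminology, describe the webs that serve as models, and give precise statements. The chapter ends with the sources of the ideas used.

\subsection{Webs and abelian relations}

Let $M$ be a germ of complex manifold of dimension $m$. Let $\T=\{\F_1,\dots,\F_d\}$ be a family of regular foliations of codimension $r$, with conormal bundles $E_j\subset T^*M$. We call $\T$ a \emph{web of type $(r,n)$}, where $n\ge2$, if any $n$ of the $E_j$ are in direct sum. Unlike \cite{CG2,PT}, we allow $m>rn$. A subweb is \emph{planar} if $r=1$ and it is the pull-back of a web on a surface.

Let $u_j:M\to\C^r$ be a submersion defining $\F_j$. A \emph{closed normal} of $\F_j$ is the pull-back by $u_j$ of an $r$-form. An \emph{abelian relation} is a $d$-tuple $(\phi_j)$ of closed normals with sum zero. The \emph{rank} $\rk\T$ is the dimension of the space $V$ of these relations.

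The terms of lowest order of a relation at a point $x$ make up its \emph{initial form}. It is a relation of the tangent web, which is a constant web on $T_xM$. The initial forms span a space of dimension $\rk\T$. We shall use the bound
\begin{equation}\label{CG}
\rk\T\le\rho_{r,n}(d)=\frac{d^{r+1}}{(r+1)!\,(n-1)^r}+O(d^r),
\end{equation}
in particular for tangent webs. It is proved in \cite{CG2} and \cite[\S2.1, \S3.2]{PT} for $m=rn$. For $m>rn$, restrict to a general submanifold of dimension $rn$.

A second invariant will be useful. At a general point $x$, restrict the forms of degree $h$ on $T_x^*M$ to the spaces $E_j$, and set
\[
v(\T)=\sum_{h\ge0}\dim\operatorname{coker}\Bigl(S^hT_xM\to\bigoplus_jS^hE_{j,x}^*\Bigr).
\]
We shall see that $\rk\T\le v(\T)<\infty$.

All our conclusions hold after moving the base point of $M$ to a general nearby point.

\subsection{Incidence webs}

\begin{definition}
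An \emph{incidence structure} on $M$ is a smooth family $\pi:P\to M$ of compact connected curves $\Gamma_x$, together with a regular foliation $\G$ of codimension $r+1$ on $P$ which is not tangent to $\Gamma_x$ at its general point. The annihilator of $d\pi(T\G)$ then extends to a subbundle $E$ of rank $r$ of $T_x^*M\otimes\cO_{\Gamma_x}$. The \emph{degree} of the structure is $\deg E^*$.

A web is an \emph{incidence web} for this structure if each $\F_j$ is the pull-back of $\G$ by a section $\theta_j$ of $\pi$ whose image is a union of leaves.
\end{definition}

In the local leaf spaces of $\G$, which have dimension $r+1$, the section $\theta_j$ becomes a hypersurface $Z_j$. A leaf of $\F_j$ is the set of curves through a given point of $Z_j$.

\begin{definition}
The structure is \emph{algebraic} if the leaves of $\G$ are the fibres of a meromorphic map $\varphi$ from $P$ to a projective variety $X$ of dimension $r+1$. An incidence web for it is \emph{algebraic} if there is an algebraic hypersurface $Z\subset X$ such that each $\varphi\circ\theta_j$ is a map of rank $r$ into $Z$. A relation is \emph{of Abel type} if its components are the residues of $\varphi^*\Phi$ along the sections $\theta_j$, for a rational $(r+1)$-form $\Phi$ on $X$.
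\end{definition}

An algebraic incidence web is thus obtained by mapping $M$ to a Chow variety of curves on $X$ and following some of their intersection points with $Z$. The webs of \cite[\S1.4]{PT} are of this kind.

\begin{example}
Let $X_0$ be the total space of $\cO(n-1)^{r-1}\oplus\cO(n-1+\delta)$ over $\P^1$. Its sections form a space of dimension $rn+\delta$. Let $Z$ be defined by a general weighted form $F$ of degree $d$. The top forms on $X_0$ with a simple pole along $Z$ correspond to the weighted forms of degree $d-r(n-1)-\delta-2$. By the residue theorem they give abelian relations. Restricting to a general analytic submanifold of dimension $rn$, we obtain a web of type $(r,n)$ and of rank at least
\[
\Bigl(\frac{n-1}{n-1+\delta}+o(1)\Bigr)\rho_{r,n}(d).
\]
So below the maximal rank new families of curves occur, and $M$ need not be open in the Chow variety. One can also add arbitrary foliations to such a web. This is why our statements concern subwebs.
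\end{example}

\subsection{Statement of the results}

The first result holds in every codimension and requires only pairwise transversality.

\begin{theorem}\label{A}
Given $m,r$ and $\eps>0$, there is a constant $C$ with the following property. Every $d$-web $\T$ of type $(r,n)$ in dimension $m$, with $d\ge C$, contains disjoint subwebs $\T_1,\dots,\T_s$, $s\le C$, such that:
\begin{enumerate}
\item each $\T_i$ is planar or is an incidence web of degree at most $C$;
\item the initial forms of relations of $\T$ whose components vanish outside $\bigcup\T_i$ have codimension at most $\eps d^{r+1}$ among all initial forms.
\end{enumerate}
In particular $\rk\T\le\rho_{r,n}(d')+\eps d^{r+1}$, where $d'$ is the number of foliations of $\bigcup\T_i$.
\end{theorem}

Part (1) of the theorem stated at the beginning follows by taking $\eps$ small.

\smallskip
For the second result we need a condition on curves in a Grassmannian. Let $T$ be a vector space and $\Gamma$ the normalization of an irreducible curve in the Grassmannian of $r$-planes of $T^*$. Let $E\subset T^*\otimes\cO_\Gamma$ be the tautological bundle and $N=E^*$. The fibres $E_\theta$ are the \emph{rulings} of $\Gamma$. They sweep out a \emph{scroll} $Y\subset\P(T^*)$, and $\deg N$ is the \emph{degree} of $\Gamma$.

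Differentiation along $\Gamma$, written with a dot, defines the second fundamental form $E_\theta\to T^*/E_\theta$. For a nonzero $\zeta\in T^*$, let $\Theta_\zeta\subset\Gamma$ be the zero scheme of $\zeta$ viewed as a section of $T^*/E$. It parametrizes the rulings through $\zeta$.

\begin{definition}\label{sep}
The curve $\Gamma$ is \emph{separated} if its second fundamental form has rank at least $2$ everywhere, and if the restriction map
\[
\wedge^rT\longrightarrow H^0(\Theta_\zeta,\det N)\oplus\wedge^rF^*
\]
is surjective for every $\zeta\neq0$ and every $r$-plane $F\subset T^*$ which is not a ruling.
\end{definition}

For $r\ge2$ this holds whenever $\P(E)$ is embedded in $\P(T^*)$. We apply the definition to the tangent space at the generic point of $M$, as explained in \S\ref{symb}.

\begin{theorem}\label{B}
Given $m$, $r\ge2$ and $e$, there is a constant $C$ with the following property. Let $\T$ be a $d$-web of type $(r,n)$, and let $\Gamma$ be a separated curve of degree at most $e$. Let $\T_1$ consist of the foliations whose conormal space is a ruling of $\Gamma$. Suppose that
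\[
\Delta=\rk\T-v(\T\setminus\T_1)-Cd^r>0.
\]
Then $\T_1$ is an incidence web for an algebraic structure. It has at least $\Delta$ independent relations of Abel type. It contains an algebraic incidence subweb with $d'$ foliations, where $\rho_{r,n}(d')\ge\Delta$.
\end{theorem}

When $\T_1=\T$ the hypothesis is $\rk\T>Cd^r$, one power of $d$ below the maximal rank. The last statement has no hypothesis on scrolls.

\begin{theorem}\label{Cthm}
Fix $r\ge2$, $n\ge2$, $m\ge rn$ and
\[
\lambda>\lambda_0=\frac{n-1}{n-1+\lceil r/2\rceil}.
\]
For $d$ large, every $d$-web $\T$ of type $(r,n)$ with $\rk\T\ge\lambda\rho_{r,n}(d)$ contains an algebraic incidence subweb with more than $d/2$ foliations. Moreover $\T$ has at least $\frac34\rk\T$ independent relations of Abel type for the same structure.
\end{theorem}

\subsection{Notes on the origin of the problem}

The algebraization problem goes back to Blaschke and his school \cite{BB}. It was taken up by Griffiths \cite{Gr} and by Chern and Griffiths \cite{CG1,CG2}. In codimension one, Tr\'epreau \cite{Tr} needs maximality only in valuations $0$ and $1$. In higher codimension, \cite{PT} uses the full maximal rank and a classification of extremal projective varieties, which plays no role here. Recently Fazoli and Pereira \cite{FP} proved, with no hypothesis on the rank, that the relations of a codimension one web on a projective manifold are Liouvillian. There the web is algebraic from the outset.

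Our model is the theory of curves of nearly maximal genus of Eisenbud and Harris \cite{Ha}. Lemma~\ref{plane} is an elementary form of a known principle: points that fail to impose independent conditions in high degree lie on a curve of low degree. See \cite{Ba} for a sharper version.

The foliation $\G$ of \S\ref{integ} is the analogue of Penrose's twistor foliation \cite{Pe} and of the isoclinic structures of Akivis \cite{Ak}. The trace of \S\ref{ext} is the Abel--Radon transform \cite{Gr,HP}. The bound on the transcendence degree near a positive curve is Siegel's argument, as in \cite{Hart}.

The transport equation of \S\ref{transp} is that of geometrical optics. Its use to produce new linear conditions on initial forms is, as far as we know, new. It takes the place of the rank computation in \cite{Tr}, which is not available without extremality.

\section{The geometry of the conormal spaces}

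In this chapter we show that the conormal spaces which matter for the rank lie on a few curves of bounded degree. We then bound the contribution of each curve.

\subsection{Symbols and defects}\label{symb}

Let $K$ be an algebraic closure of the field of meromorphic germs on $M$. The derivations $\partial_1,\dots,\partial_m$ extend to $K$. Put $T=\bigoplus K\partial_i$, $S=\operatorname{Sym}T$ and $\D=K[\partial_1,\dots,\partial_m]$. We view $E_j$ as a subspace of $T^*$. Any finite set of data defined over $K$ is holomorphic near a general point of $M$.

Constants, including those implied by $O(\cdot)$, depend on $m$, $r$ and the parameters already fixed. They never depend on $d$ or on the web. An algebraic object is \emph{bounded} if it is defined by a bounded number of polynomials of bounded degree. This property is preserved by the usual operations of algebraic geometry and by differentiation of the coefficients.

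Let $J=\{1,\dots,d\}$ and let $S_j$ be the ring of polynomial functions on $E_j$. For $I\subset J$ put $S_I=\bigoplus_{j\in I}S_j$.

Choose a constant $w\in\wedge^rT$ such that the functions $\psi_j=\langle du_{j,1}\wedge\dots\wedge du_{j,r},w\rangle$ are nonzero. Let $\mathcal M_j$ be the quotient of $\D$ by the operators that kill all functions $\psi_j\,g(u_j)$. For the filtration by order, its graded module is $S_j$. Let $\one=(1,\dots,1)$, and let $G\subset S_J$ be the module of symbols of elements of $\D\one\subset\bigoplus\mathcal M_j$. It contains $G_0=S\one$. Define
\[
\df(I)=\dim_K S_I/(G\cap S_I),\qquad \df_0(I)=\dim_K S_I/(G_0\cap S_I).
\]
Both functions are subadditive. We have $\df\le\df_0$ and $\df_0(J)=v(\T)$.

A relation $(\phi_j)$ defines the linear form $(Q_j)\mapsto\sum Q_j\langle\phi_j,w\rangle$ on $\bigoplus\mathcal M_j$, and this form vanishes on $\D\one$. Initial forms at a general point are therefore orthogonal to $G$. Hence:
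\begin{equation}\label{proj}
\parbox{0.8\textwidth}{\emph{the projection of the space of initial forms to the components indexed by $I$ has dimension at most $\df(I)$.}}
\end{equation}
In particular $\rk\T\le v(\T)$.

For $i\neq j$, every linear form on $E_j$ extends to one vanishing on $E_i$. Taking products, we see that $G_0$ contains all elements of degree $\ge d-1$. So relations have valuation less than $d$, and
\begin{equation}\label{triv}
\df_0(I)=O(|I|\,d^r).
\end{equation}
Similarly, if $G\cap S_j$ contains a nonzero element of degree $h$, then
\begin{equation}\label{single}
\df(\{j\})=O(h\,d^{r-1}).
\end{equation}

\subsection{Curves of conormal spaces}

\begin{lemma}\label{plane}
Let $\Sigma$ be a set of at most $d$ points of the affine plane, and let $ab>d$. There is a nonzero polynomial $f$ of bidegree $(a',b')$, with $a'\le d/b$ and $b'\le d/a$, with the following property. For each $p\in\Sigma$ with $f(p)\neq0$, some polynomial of bidegree at most $(2a,2b)$ vanishes on $\Sigma\setminus\{p\}$ and not at $p$.
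\end{lemma}

\begin{proof}
Work on $\P^1\times\P^1$. The forms of bidegree $(a-1,b-1)$ vanishing on $\Sigma$ make up a space of dimension at least $ab-d$. Let $f$ be their greatest common divisor. Then $(a-a')(b-b')\ge ab-d$, which gives the bounds on $a'$ and $b'$.

Two general members are $fg_1$ and $fg_2$, with $g_1,g_2$ coprime, of class $D$ say. The points of $\Sigma$ where $f\ne0$ lie on the finite scheme $\{g_1=g_2=0\}$. Since $H^1(\cO(D))=H^2(\cO)=0$, the Koszul complex shows that this scheme imposes independent conditions on $|2D|$. It remains to multiply by $f$.
\end{proof}

\begin{proposition}\label{curves}
Let $\eps>0$ and let $d$ be large. There are a bounded number of bounded curves $\Gamma_1,\dots,\Gamma_s$ and a partition $J=J_0\sqcup\dots\sqcup J_s$ with $\df_0(J_0)\le\eps d^{r+1}$. For $i\ge1$, the set $J_i$ has at least $\sqrt d$ elements. Apart from boundedly many omissions, it consists of all $j$ such that $E_j$ is a ruling of $\Gamma_i$.
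\end{proposition}

\begin{proof}
Take linear forms $\ell_0,\ell_1,\ell_2,k_1,\dots,k_{r-1}$ on $T^*$ whose coefficients are independent indeterminates over $K$. Let $H=\{k_1=\dots=k_{r-1}=0\}$. An $r$-plane $F$ defined over $K$ meets $H$ in a line. Let $p(F)$ be the value of $(\ell_1/\ell_0,\ell_2/\ell_0)$ on this line. The points $p(E_j)$ are distinct.

Apply Lemma~\ref{plane} to these points with $a=b=\lceil\tau d\rceil$, where $\tau>0$ is small. The degree of $f$ is at most $2/\tau$. Expanding the equation $f(p(F))=0$ in a basis over $K$, we see that it defines a bounded closed subset $W$ of the Grassmannian over $K$.

Let $W'$ be a component of $W$, sweeping out $Y'\subset\P(T^*)$. Then $f$ vanishes on the generic section $Y'\cap\P(H)$. A generic plane projection of this section is thus not dominant, so $\dim Y'\le r$. If $\dim W'\ge2$, infinitely many planes of $W'$ pass through a general point of $Y'$, and they fill its tangent space. Then $r\ge2$, $Y'$ is linear, and $W'$ contains at most one $E_j$. So all but boundedly many of the $E_j\in W$ lie on components of dimension one.

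Let $I=\{j: E_j\notin W\}$. For $j\in I$, the plane $E_j$ lies in no $Y'$, since $f(p(E_j))\neq0$. Hence a form $A$ of bounded degree over $K$ vanishes on every $Y'$ and on no $E_j$ with $j\in I$.

Let $Q=S_I/(G_0\cap S_I)$, with scalars extended. Multiply $A$ by the homogenized polynomials of Lemma~\ref{plane}. This shows that $Q/(k_1,\dots,k_{r-1})Q$ vanishes in degrees $\ge4\tau d+O(1)$. Its dimension is therefore at most $(4\tau d+O(1))d$. This many elements generate $Q$ over the polynomials in the $k_i$. As $Q$ vanishes in degrees $\ge d-1$, we get
\[
\df_0(I)\le(4\tau d+O(1))\,d^{r}.
\]

Finally, let $J_0$ consist of $I$, of the indices lying on no curve of $W$ or on two of them, and of those lying on a curve that carries fewer than $2\sqrt d$ of the $E_j$. By \eqref{triv} the added indices cost $O(d^{r+1/2})$.
\end{proof}

\begin{lemma}\label{scroll}
Let $\Gamma$ be a curve of degree $e$, with scroll $Y$, having at least $n$ of the $E_j$ among its rulings.
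\begin{enumerate}
\item The map $\P(E)\to Y$ is finite and birational. Every $E_j$ contained in $Y$ is a ruling.
\item $N$ has a filtration whose quotients are line bundles of degrees $a_i\ge n-1$. In particular the \emph{excess} $\delta=e-r(n-1)$ is nonnegative.
\item If $m\ge r+2$, some form of degree $O(\sqrt d)$ is nonzero on $Y$ and vanishes on every $E_j$ which is not a ruling.
\end{enumerate}
\end{lemma}

\begin{proof}
By semicontinuity, $n$ general rulings are in direct sum. So no point lies on all rulings, and a general ruling meets only finitely many others, in proper subspaces. This gives the first part of (1). A plane in $Y$ which is not a ruling meets infinitely many rulings, hence all of them. It cannot be an $E_j$.

For (2), the sections in $T$ that vanish at $n-1$ general points generate $N$ generically. Choose $r$ generically independent ones and saturate the flag of subsheaves they span. Each quotient has a nonzero section with $n-1$ zeros.

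For (3), project generically to $\P^{r+1}$. Then $Y$ becomes an irreducible hypersurface which contains none of the planes in question. Vanishing on these planes imposes $O(dh^{r-1})$ conditions on forms of degree $h$. So there is a nonzero solution with $h=O(\sqrt d)$. Divide it by the largest possible power of the equation of the hypersurface.
\end{proof}

We shall use that a form of degree $h$ which is nonzero on $Y$ vanishes on at most $h\deg Y$ rulings.

\subsection{A refinement of the Chern--Griffiths bound}

\begin{proposition}\label{bound}
In Proposition~\ref{curves}, let $d_i=|J_i|$ and let $\delta_i$ be the excess of $\Gamma_i$. If $r\ge2$ and $d$ is large, then
\[
v(\T)\le\sum_{i=1}^s\frac{n-1}{n-1+\delta_i}\cdot\frac{d_i^{r+1}}{(r+1)!\,(n-1)^r}+2\eps d^{r+1}.
\]
\end{proposition}

\begin{proof}
We bound $\df_0(J_i)$. Take the form of Lemma~\ref{scroll}(3), and multiply it by linear forms vanishing on the omitted rulings. We get a form $A$ of degree $O(\sqrt d)$, nonzero on the scroll, with $AS\one\subset G_0\cap S_{J_i}$. In degrees less than $d$, the module $S_{J_i}/AS_{J_i}$ has total dimension $O(d^{r+1/2})$. Hence
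\[
\df_0(J_i)\le\sum_{h<d}\dim\operatorname{coker}\bigl(S^hT\to (S_{J_i})_h\bigr)+O(d^{r+1/2}).
\]

The map $S^hT\to H^0(S^hN)$ has a cokernel of dimension $O(1+h^{r-1})$, because $\P(E)\to Y$ is finite and birational. Let $D$ be the divisor on $\Gamma_i$ formed by one point over each $E_j$, $j\in J_i$. The evaluation of $H^0(S^hN)$ on $D$ has a cokernel of dimension at most $h^1(S^hN(-D))$. By Lemma~\ref{scroll}(2) and Riemann--Roch,
\begin{align*}
\sum_hh^1(S^hN(-D))&\le\sum_{k\in\mathbb N^r}\max\Bigl(d_i+O(1)-\sum_la_lk_l,\,0\Bigr)\\
&=\frac{d_i^{r+1}}{(r+1)!\prod a_l}+O(d^r).
\end{align*}
Finally $\prod a_l\ge(n-1)^{r-1}(n-1+\delta_i)$.
\end{proof}

\section{Incidence structures}

We now use the integrability of the foliations. Let $\Gamma$ be one of the curves of Proposition~\ref{curves}. If its second fundamental form has generic rank at least two, $\Gamma$ determines an incidence structure. If the rank is one, which is always so when $r=1$, each foliation has an additional invariant $q_j$ of second order. The main point of the chapter is that the abelian relations also constrain the $q_j$.

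\subsection{Integrability conditions}\label{integ}

Write $E_j=E_{\theta_j}$ for the foliations carried by $\Gamma$. Choose a bounded rational function $t$ on $\Gamma$ with distinct finite values $t_j=t(\theta_j)$. Extend the $\partial_i$ to $K(\Gamma)$ by $\partial_it=0$, and let $d_M$ be the corresponding exterior derivative. The dot now denotes $\partial/\partial t$.

Choose a bounded rational frame $\omega_1,\dots,\omega_r$ of $E$. We discard without further mention the boundedly many $j$ at which a bounded choice degenerates. By \eqref{triv} this is harmless.

The foliation $\F_j$ is integrable, so $\tau=dt_j$ solves, at $\theta_j$, the linear system
\begin{equation}\label{lin}
\tau\wedge\dot\omega_i+d_M\omega_i\equiv0\pmod E,\qquad i=1,\dots,r,
\end{equation}
in the unknown $\tau\in T^*/E$. This system is bounded and has solutions at an unbounded number of points. It therefore has a bounded rational solution on $\Gamma$, which we lift to a $1$-form $\sigma$.

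\begin{lemma}\label{rank2}
Suppose that the second fundamental form has generic rank at least two and that $\Gamma$ carries sufficiently many foliations. Then all but boundedly many of them form an incidence web with fibre $\Gamma$. If the rank is at least two everywhere, there is no exception, and $\G$ is nowhere tangent to the fibres.
\end{lemma}

\begin{proof}
The solution of \eqref{lin} is unique. Consider the distribution $\G$ spanned by the fields $X+\sigma(X)\partial_t$, $X\in E^\perp$. It is tangent to each section $\theta_j$, where it induces $\F_j$. Its Frobenius tensor thus vanishes at the points $\theta_j$. Being bounded, it vanishes identically.

If the rank is at least two everywhere, the linear part of \eqref{lin}, written in a local parameter, is injective at every point. The solution is then regular everywhere, and uniqueness applies to every $\theta_j$.
\end{proof}

For the rest of the chapter the generic rank is one, so that $\dot E\subset E+\langle\eta\rangle$ for a rational $1$-form $\eta$.

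If $E+\langle\eta\rangle$ is constant along $\Gamma$, it is a space of dimension $r+1$ containing two independent $r$-planes. Then $r=1$, and all the $du_j$ are combinations of two of them. The subweb is planar.

We suppose from now on that $E+\langle\eta\rangle$ is not constant. The solutions of \eqref{lin} are the forms $\sigma+q\eta$. So there are $q_j\in K$ with
\begin{equation}\label{dt}
dt_j\equiv\sigma+q_j\eta\pmod{E_j}.
\end{equation}

\subsection{A transport equation}\label{transp}

\begin{lemma}\label{powers}
Fix an integer $k$. There is a form $A$ of degree $O(\sqrt d)$, nonzero on the scroll $Y$, with the following properties. It vanishes on each $E_j$ which is discarded or is not a ruling, and
\[
\bigl(q_j^{\,i}\,A|_{E_j}\bigr)_j\in G\qquad\text{for }0\le i\le k.
\]
\end{lemma}

\begin{proof}
Let $\widehat Y\subset T^*$ be the cone over $Y$ and $L$ its function field over $K$. It contains $K(\Gamma)$. The tangent space to $\widehat Y$ at a general point $\zeta$ is $E+\langle\eta\rangle$.

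Choose a rational frame $X_1,\dots,X_{m-r-1}$ of $(E+\langle\eta\rangle)^\perp$, and a field $X_0\in E^\perp$ with $\eta(X_0)=1$. Below, the index $a$ is at least $1$. Note that $\dot X_a\in E^\perp$.

Let $R$ be a form of degree $g$ vanishing on $Y$. On $\widehat Y$ its gradient is $R_\zeta=\sum c_aX_a$, with $c_a\in L$. Such gradients span $(E+\langle\eta\rangle)^\perp$. Put
\[
\kappa=\sum c_a\,\eta(\dot X_a)=-\dot\eta(R_\zeta).
\]
Since $\dot\eta\notin E+\langle\eta\rangle$, we can choose a bounded $R$ with $\kappa\neq0$. Let $\widehat R=R(x,\partial)\in\D$, with the coefficients on the left.

Fix a foliation $\F_j$ carried by $\Gamma$ and a first integral $u$ of it. We drop the index $j$. If an element $Q\in\mathcal M_j$ has order at most $h$ and symbol $s$, then $s(x,du)$ is the coefficient of $z^h$ in $\psi^{-1}e^{-zu}Q(\psi e^{zu})$. As $R(x,du)=0$, Leibniz's rule shows that $\widehat RQ$ has order at most $h+g-1$, with symbol
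\begin{equation}\label{T}
\Lambda s=Xs+\beta s,\qquad \beta=X\log\psi+\tfrac12\dv X-\tfrac12\sum_iR_{\zeta_ix_i}.
\end{equation}
Here $X$ is the vector field $R_\zeta(x,du)$ on $M$.

Call an expression \emph{fixed} if it is the value at $(x,du)$ of a bounded element of $L$ that does not depend on $j$ or $u$. We examine the terms of \eqref{T}.

\smallskip\noindent
1) \emph{The derivative of a fixed expression along $X_a$ is fixed.} For any form $R'$ vanishing on $Y$, differentiating $R'(x,du)=0$ gives $u''\cdot R'_\zeta=-R'_x$. So the derivative of $du$ along $R'_\zeta$ is fixed, and these vectors span the $X_a$.

\smallskip\noindent
2) \emph{$X\log\psi$ is fixed.} Write $du_{j,1}\wedge\dots\wedge du_{j,r}=\psi'\,\Omega$ with $\Omega=\omega_1\wedge\dots\wedge\omega_r$. Then $\psi/\psi'$ is fixed. Since $\omega_i(X_a)=\dot\omega_i(X_a)=0$ and $X_at=\sigma(X_a)$, the Lie derivative of $\omega_i$ along $X_a$ is
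\[
\iota_{X_a}d_M\omega_i+\sigma(X_a)\,\dot\omega_i,
\]
which is fixed. The Lie derivative of $\psi'\Omega$ is zero. Hence $X_a\log\psi'$ is fixed.

\smallskip\noindent
3) \emph{$\dv X-\kappa q$ is fixed.} We have $\dv X=\sum(X_ac_a+c_a\dv X_a)$. The divergence of $X_a(x,t(x))$ is a fixed expression plus $dt(\dot X_a)$. By \eqref{dt} this last term equals $\sigma(\dot X_a)+q\,\eta(\dot X_a)$.

\smallskip\noindent
4) \emph{$Xq+\kappa q^2$ is affine in $q$, with fixed coefficients.} By \eqref{dt}, $q=X_0t-\sigma(X_0)$. Therefore
\[
X_aq=dt([X_a,X_0])+X_0\bigl(\sigma(X_a)\bigr)-X_a\bigl(\sigma(X_0)\bigr).
\]
The last two terms are affine in $q$. The bracket is a fixed field minus $q\dot X_a$. It is tangent to $\F_j$, so we may evaluate $dt$ on it by \eqref{dt}. The term in $q^2$ is $-q^2\eta(\dot X_a)$.

\smallskip
It follows that $\Lambda$ is induced by a single operator on $L[q]$, and that
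\[
\Lambda(cq^i)=\bigl(\tfrac12-i\bigr)\kappa\,c\,q^{i+1}+\text{terms of lower degree in }q\qquad(c\in L).
\]
The factor $\frac12-i$ never vanishes. So $\Lambda^i1$ has degree exactly $i$ in $q$.

Let $A_1$ be a form of degree $\alpha=O(\sqrt d)$, nonzero on $Y$, which vanishes on the discarded $E_j$ and on those which are not rulings (Lemma~\ref{scroll}). For $i\le k$, consider $\widehat A_1^{\,k+1}\widehat R^{\,i}\one$. Its components at the planes just mentioned have order at most $ig+(k+1)(\alpha-1)$. This is less than $i(g-1)+(k+1)\alpha$. So $G$ contains the element equal to $A_1^{k+1}\Lambda^i1$ on the retained rulings and to zero elsewhere.

Each $q^i$, $i\le k$, is a combination of the $\Lambda^l1$, $l\le i$, with bounded homogeneous coefficients in $L$. Let $A_2$ be a common denominator. Then $A=A_1^{k+1}A_2$ has the required properties.
\end{proof}

\subsection{Proof of Theorem~\ref{A}}

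By \eqref{proj}, Proposition~\ref{curves} and \S\ref{integ}, it remains to treat one curve $\Gamma$ of rank one which is not planar. We show that its foliations, apart from a set whose defect is an arbitrarily small multiple of $d^{r+1}$, split into boundedly many incidence webs of bounded degree.

Apply Lemma~\ref{plane} to the points $(t_j,q_j)$, with $a=\lceil\tau d\rceil$ and $b$ a large constant. We choose $\tau$ first and $b$ afterwards. In what follows $C_0$ denotes constants independent of $\tau$ and $b$. Write $t=t_1/t_0$ on $Y$, with bounded forms $t_0,t_1$. Let $A$ be given by Lemma~\ref{powers} for $k=2b$.

\smallskip
Suppose first that $f(t_j,q_j)\neq0$, and let $p_j$ be the separating polynomial of Lemma~\ref{plane}. The element $At_0^{2a}\,p_j(t,q)$ belongs to $G\cap S_j$. Its degree is at most $C_0\tau d+O(\sqrt d)$, and it is nonzero for all but $O(\sqrt d)$ indices. By \eqref{triv} and \eqref{single}, these $j$ have total defect at most $C_0\tau d^{r+1}+O(d^{r+1/2})$.

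\smallskip
The other points $(\theta_j,q_j)$ lie on the curve $\{f=0\}\subset\Gamma\times\P^1$. The factors of $f$ not involving $q$ account for at most $a'$ of them. Remove these factors, and make $f$ squarefree. On each component $\Gamma'$ of the remaining curve, $q$ is a rational function. The fields
\[
X+\bigl(\sigma(X)+q\,\eta(X)\bigr)\partial_t,\qquad X\in E^\perp,
\]
span a distribution on the total space of $\Gamma'$.

The derivatives of $q$ are given by $\partial q=-\partial f/f_q$. So the components of the Frobenius tensor, multiplied by $f_q$, have degree at most $C_0(a'+1)$ along $\Gamma$ and at most $b'+C_0$ in $q$. By \eqref{dt}, the tensor vanishes at each $(\theta_j,q_j)$ where $f_q\neq0$, as in Lemma~\ref{rank2}.

By B\'ezout's theorem, the number of points with $f_q=0$, or lying on a component where the distribution is not integrable, is at most
\[
C_0(a'+1)(b'+1)\le C_0\,(d/b+1)(1/\tau+1).
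\]
For $b$ large this is an arbitrarily small multiple of $d$, and \eqref{triv} applies.

The remaining points lie on integrable components, whose degrees over $\Gamma$ add up to at most $b'\le1/\tau$. Normalize such a component and saturate the distribution. The resulting foliation is singular only in codimension two, so it is regular along a general fibre. It is an incidence structure of bounded degree, and the sections $(\theta_j,q_j)$ are invariant.

This proves (1) and (2). The last assertion follows from \eqref{CG}, applied to the tangent web of $\bigcup\T_i$. \qed

\section{Algebraicity results}

We prove Theorem~\ref{B} in three steps. Almost all the relations of $\T_1$ extend to meromorphic forms on the leaf space of $\G$. The foliations outside $\T_1$ can be eliminated by differential operators of bounded order. The forms obtained then make the leaf space algebraic. Theorem~\ref{Cthm} follows once we know that curves of small excess are separated.

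\subsection{Extension of abelian relations}\label{ext}

We keep the hypotheses of Theorem~\ref{B}. Let $d_1$ be the number of foliations of $\T_1$. We have $\rk\T\le v(\T\setminus\T_1)+O(d_1d^r)$. By choosing $C$ large, we may therefore assume that $d_1$ exceeds any given constant.

Lemma~\ref{rank2} gives an incidence structure nowhere tangent to the fibres. Near a general fibre, its leaf space is a manifold $U$ of dimension $r+1$. This manifold contains the fibre, still written $\Gamma$, with normal bundle $N$. The foliations of $\T_1$ correspond to disjoint germs of hypersurfaces $Z_j$ transverse to $\Gamma$. Their closed normals are the $r$-forms on the $Z_j$. Put $Z=\sum Z_j$.

Let $B_h=H^0(\Gamma,\det N\otimes S^hN)$, and consider the natural map
\[
\mu_h:S^hT\otimes\wedge^rT\longrightarrow B_h.
\]
Let $\nu:\P(E)\to\P(T^*)$ be the finite map onto the scroll, and let $F$ be an $r$-plane which is not a ruling. By Definition~\ref{sep} and Nakayama's lemma, $\wedge^rT$ generates the sheaf $\nu_*\det N\oplus\cO_{\P(F)}$. The pairs $(\Gamma,F)$ form a bounded family. So Serre's vanishing theorem gives a bounded $h_0$ such that
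\begin{equation}\label{surj}
S^hT\otimes\wedge^rT\to B_h\oplus(S^hF^*\otimes\wedge^rF^*)\quad\text{is onto for }h\ge h_0 .
\end{equation}
Put $c=\sum_{h<h_0}\dim B_h$. It is bounded.

\smallskip
Let $U_h$ be the subscheme defined by the $h$-th power of the ideal of $\Gamma$. The pull-back of $K_U$ to $P$ is $K_{P/M}\otimes\det E$, a subsheaf of $K_{P/M}\otimes\pi^*\Omega_M^r$. Pulling back and integrating along the fibres defines the \emph{trace}
\[
\operatorname{tr}:H^1(U_h,K_U)\longrightarrow\Omega^r_{M,x}/\mathfrak m_x^h\,\Omega^r_{M,x}.
\]
It has two properties.

First, a family $\phi=(\phi_j)$ of closed normals has a class $[\phi]_h\in H^1(U_h,K_U)$, coming from the sequence $0\to K_U\to K_U(Z)\to K_Z\to0$. By the residue theorem its trace is $\sum\phi_j$ modulo $\mathfrak m_x^h$.

Second, there is an exact sequence
\begin{equation}\label{exact}
H^1(\Gamma,K_\Gamma\otimes\det E\otimes S^hE)\to H^1(U_{h+1},K_U)\to H^1(U_h,K_U)\to0.
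\end{equation}
By Serre duality its first term is $B_h^*$, and on this term the trace is the transpose of $\mu_h$.

\begin{lemma}\label{extend}
The relations of $\T_1$ which are residues of sections of $K_U(Z)$ near $\Gamma$ form a subspace $W$ of codimension at most $c$.
\end{lemma}

\begin{proof}
By \eqref{exact}, the condition $[\phi]_{h_0}=0$ has codimension at most $c$. Suppose that $[\phi]_h=0$ for a relation $\phi$ and some $h\ge h_0$. Then $[\phi]_{h+1}$ comes from an element of $B_h^*$ with zero trace. This element is zero because $\mu_h$ is onto. So all the classes vanish. The spaces $H^0(U_h,K_U)$ are finite dimensional, so $\phi$ is the residue of a formal section of $K_U(Z)$ along $\Gamma$.

Such a formal section converges. Indeed, pull $K_U(Z)$ back to $P$ and take its direct image on $M$. The sections of $K_U(Z)$ are the sections of this vector bundle killed by a first order operator, the derivative along $\G$. The prolongations of its symbol are the spaces $H^0(\Gamma,K_U(Z)\otimes S^hE)$. They vanish for large $h$ by Lemma~\ref{scroll}(2). The system is thus of finite type, and its formal solutions converge.
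\end{proof}

\subsection{Elimination of the other foliations}

\begin{lemma}\label{elim}
We have $\rk\T\le\rk\T_1+v(\T\setminus\T_1)+O(d^r)$.
\end{lemma}

\begin{proof}
Consider all sums $\sum\phi_j$ of closed normals of $\T_1$. Let $t_h$ be the dimension of the space of their initial forms of degree $h$ at a general point. The jets of these sums are traces, so \eqref{exact} gives
\[
\sum_{h\le H}t_h\le\sum_{h\le H}\dim B_h\qquad\text{for every }H.
\]

The initial forms include the spaces $S^hE_j\otimes\det E_j$. Suppose $h\le h_0+c$. A nonzero element of $B_h$ has boundedly many zeros, and $d_1$ is large. So the annihilator of these spaces is $\ker\mu_h$, and $t_h\ge\rk\mu_h$.

The nonnegative integers $t_h-\rk\mu_h$, $h\le h_0+c$, have sum at most $c$. One of them vanishes for some $h=g$ with $h_0\le g\le h_0+c$. For this $g$, the annihilator of all the initial forms of degree $g$ is $\ker\mu_g$. By linear algebra on $g$-jets, each element of $\ker\mu_g$ is the symbol of an operator of order $g$ on $r$-forms that kills every closed normal of $\T_1$.

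Let $I$ index $\T\setminus\T_1$. These operators, applied to a relation of $\T$, give equations involving only the components in $I$. Hence $\rk\T-\rk\T_1$ is at most the codimension in $S_I$ of the submodule $G'$ generated by the restrictions of $\ker\mu_g$.

By \eqref{surj}, $\ker\mu_g$ maps onto $(S_j)_g$ for each $j\in I$. So $G'$ contains everything in degrees $\ge g+d-1$. A general element of $\ker\mu_g$ restricts to some $s\in S_I$ with no zero component. In degrees less than $g+d$, the module $S_I/sS_I$ has dimension $O(d^r)$. Finally $sS_I/Ss$ has dimension $v(\T\setminus\T_1)$.
\end{proof}

\subsection{Proof of Theorem~\ref{B}}

By Lemmas~\ref{extend} and~\ref{elim},
\begin{equation}\label{W}
\dim W\ge\rk\T-v(\T\setminus\T_1)-O(d^r).
\end{equation}
Lift $W$ to a space of sections $\Phi$ of $K_U(Z)$.

Let $\mathcal L$ be a line bundle near $\Gamma$, of degree $D$ on $\Gamma$. A section vanishing to order exactly $h$ along $\Gamma$ has a leading term in $H^0(\Gamma,\mathcal L\otimes S^hE)$. By Lemma~\ref{scroll}(2), this bundle is filtered by line bundles of degree at most $D-h$. There are two consequences.
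\begin{itemize}
\item[(a)] We have $h^0(\mathcal L)=O(1+|D|^{r+1})$. Apply this to the powers of $\mathcal L$: the meromorphic functions near $\Gamma$ form a field of transcendence degree at most $r+1$.
\item[(b)] A nonzero section of $\mathcal L$ vanishes to order at most $D$ at each point of $\Gamma$. The same holds on nearby general fibres, hence at a general point of $U$.
\end{itemize}

Suppose that the ratios $\Phi/\Phi_0$ define a map of rank at most $r$. Near a general point they are functions of $r$ coordinates. By (b), with $D=d_1+O(1)$, we get $\dim W\le\binom{D+r}{r}$. For $C$ large this contradicts \eqref{W}. So there are ratios $f_0,\dots,f_r$ with independent differentials.

Consider the field generated by all the ratios and by $\Phi_0/(df_0\wedge\dots\wedge df_r)$. By (a) it is the function field of a projective variety $X$ of dimension $r+1$. The structure is therefore algebraic. The $\Phi$ are rational forms on $X$, and the relations in $W$ are of Abel type.

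\smallskip
Call $j$ \emph{good} if the ratios of the components $\phi_j$, $\phi\in W$, define a map of rank $r$ on $Z_j$. For such $j$, the order of vanishing along $Z_j$ is a valuation of $\C(X)$. It is nontrivial, since some $\Phi$ has a pole along $Z_j$. Its residue field contains those ratios, so it has transcendence degree $r$.

By Zariski's theorem, such a valuation is that of a prime divisor on some birational model. Choose a model on which this holds for all good $j$. Each good $Z_j$ then maps with rank $r$ into an algebraic hypersurface. So the $d'$ good foliations form an algebraic incidence web.

If $j$ is not good, then near a general point the $\phi_j$ are multiples of one form by functions of $r-1$ coordinates. Their jets of order less than $d$ span a space of dimension $O(d^{r-1})$. All these jets therefore vanish on a subspace of $W$ of codimension $O(d^r)$. The initial forms of this subspace involve only good foliations. By \eqref{CG}, $\dim W\le\rho_{r,n}(d')+O(d^r)$. Together with \eqref{W}, this completes the proof. \qed

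\subsection{Curves of small excess}

\begin{proposition}\label{small}
Let $r\ge2$. Suppose that $n$ general rulings of $\Gamma$ are in direct sum and that the excess satisfies $2\delta\le r-1$. Then $\Gamma$ is separated.
\end{proposition}

For a subscheme $\Xi\subset\Gamma$ of length two, let $r+s(\Xi)$ be the rank of $T\to H^0(\Xi,N)$. For two distinct points, $s(\Xi)$ is the codimension of the intersection of the two rulings in either of them. For a double point, it is the rank of the second fundamental form.

\begin{lemma}\label{pluck}
Let $N$ be a bundle of rank $r$ on a smooth curve, generated by a space $T$ along a divisor $\Theta$ of degree $k\ge1$. Suppose that $s(\Xi)\ge k$ for each $\Xi\subset\Theta$ of length two.
\begin{enumerate}
\item For $\theta\in\Theta$, some element of $\wedge^rT$ vanishes on $\Theta-\theta$ and not on $\Theta$.
\item Let $F\subset T^*$ be an $r$-plane different from the $E_\theta$, $\theta\in\Theta$. Some element of $\wedge^rT$ vanishes on $\Theta$ and not on $F$.
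\end{enumerate}
\end{lemma}

\begin{proof}
Both assertions are clear for $k=1$. Let $k\ge2$. Choose $\theta_1\in\Theta$, lying in $\Theta-\theta$ in case (1), and a general $\xi\in E_{\theta_1}$. Put
\[
T_1=\xi^\perp,\qquad N_1=\ker(\xi:N\to\cO_{\theta_1}),\qquad\Theta_1=\Theta-\theta_1 .
\]
Then $\det N_1=\det N(-\theta_1)$.

The covector $\xi$ lies in no other ruling over $\Theta$. If $\theta_1\in\Theta_1$, then $\dot\xi\notin E_{\theta_1}$. So $T_1$ generates $N_1$ along $\Theta_1$. The new rulings in $T^*/\xi$ are the images of $E_{\theta'}$ for $\theta'\neq\theta_1$, and of $E_{\theta_1}+\langle\dot\xi\rangle$.

An element of $T_1$ that vanishes on $\Xi$ as a section of $N_1$ also does so as a section of $N$. Hence $s(\Xi)$ drops by at most one, and (1) follows by induction.

For (2), we have $\xi\notin F$, and we must check that the image of $F$ is not a new ruling over $\Theta_1$. Suppose that it is, for general $\xi$.

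If this happens at $\theta'\neq\theta_1$, then $E_{\theta_1}$ lies in $F+E_{\theta'}$, a space of dimension $r+1$. If it happens at $\theta_1$, the second fundamental form there takes its values in the line $(F+E_{\theta_1})/E_{\theta_1}$. In both cases $s(\Xi)\le1$ for some $\Xi\subset\Theta$, a contradiction. So (2) also follows by induction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{small}]
We first show that $\Gamma$ is rational. Fix general points $\theta_3,\dots,\theta_n$ and a general subspace $T'\subset T$ of dimension $rn$. The determinant of $T'\to\bigoplus_{i=1}^nN_{\theta_i}$, as a function of $(\theta_1,\theta_2)$, is a nonzero section of $\det N\boxtimes\det N$. It vanishes to order at least $r$ on the diagonal and on the fibres over $\theta_3,\dots,\theta_n$.

The residual divisor is an effective correspondence of bidegree $(\delta,\delta)$. It acts on holomorphic $1$-forms as multiplication by $-r$. By the Cauchy--Schwarz inequality, the $L^2$ norm of this action is at most $\delta$. As $\delta<r$, there are no nonzero holomorphic forms.

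Thus $N$ is a sum of line bundles of degree at least $n-1\ge1$ on $\P^1$, and $h^0(N)=rn+\delta$. The image of $T$ in $H^0(N)$ has dimension at least $rn$, so its codimension is at most $\delta$. Therefore
\[
s(\Xi)\ge r-\delta\ge\max(2,\delta+1)\qquad\text{for every }\Xi .
\]
This gives the condition on the second fundamental form.

Let $k$ be the length of $\Theta_\zeta$. The covector $\zeta$ defines a surjection $N\to\cO_{\Theta_\zeta}$. Its kernel $N'$ is generically generated by $\zeta^\perp\subset T$, so $H^1(N')=0$. Hence
\[
rn+\delta-k=h^0(N')\ge rn-1,
\]
that is, $k\le\delta+1$. Lemma~\ref{pluck} applies to $\Theta_\zeta$ and to its subschemes. Part (1), applied along a maximal chain of subschemes, gives surjectivity onto $H^0(\Theta_\zeta,\det N)$. Part (2) gives the remaining factor.
\end{proof}

\subsection{Proof of Theorem~\ref{Cthm}}

Choose $\eps'>0$ small compared with $\lambda-\lambda_0$. Apply Propositions~\ref{curves} and~\ref{bound} with $\eps$ small compared with $\eps'$. Put $x_i=d_i/d$ and $w_i=(n-1)/(n-1+\delta_i)$. Since $\rk\T\le v(\T)$, for $d$ large we have
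\[
\lambda\le\sum w_ix_i^{r+1}+\eps',\qquad\sum x_i\le1 .
\]
So some index, say $i=1$, satisfies $w_1x_1^r\ge\lambda-\eps'>\lambda_0$.

The inequality $w_1>\lambda_0$ means that $\delta_1<\lceil r/2\rceil$, that is, $2\delta_1\le r-1$. By Proposition~\ref{small}, $\Gamma_1$ is separated. Let $\T_1$ consist of all the foliations that it carries.

We have $\lambda_0\ge1/(1+\lceil r/2\rceil)\ge2^{1-r}$, so $x_1>1/2$. Proposition~\ref{bound}, applied to $\T\setminus\T_1$, gives
\[
v(\T\setminus\T_1)\le(2^{-r-1}+\eps')\,\rho_{r,n}(d)\le(\lambda_0/4+\eps')\,\rho_{r,n}(d).
\]
For $d$ large, the number $\Delta$ of Theorem~\ref{B} is therefore at least $\frac34\rk\T$. That theorem provides the relations of Abel type. It also provides an algebraic incidence subweb with $d'$ foliations, where
\[
\rho_{r,n}(d')\ge\tfrac34\lambda\,\rho_{r,n}(d)\ge3\cdot2^{-r-1}\rho_{r,n}(d).
\]
By \eqref{CG}, this forces $d'>d/2$ for $d$ large. \qed

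\end{document}
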